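\documentclass{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sym}{\mathbb{S}}
\newcommand{\TT}{\mathbb{T}}
\renewcommand{\P}{\mathcal{P}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\dd}{\mathrm{d}}
\renewcommand{\div}{\operatorname{div}}
\newcommand{\curl}{\operatorname{curl}}
\newcommand{\ord}{\operatorname{ord}}

\begin{document}

\title[Degree-uniform finite element complexes]
{Degree-uniform finite elements for the elasticity complex and other
BGG complexes in any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}


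\begin{abstract}
We show that the elasticity complex has conforming simplicial finite
element discretizations which are stable uniformly in both the mesh size
and the polynomial degree. The result holds in every space dimension and
on every shape regular mesh of a Lipschitz polyhedron. It applies to
every complex of homogeneous constant coefficient operators which
resolves a finite dimensional kernel, including the Hessian, divdiv, and
conformal deformation complexes. The finite element spaces are spaces of
supersplines. The main step is the construction of one local homotopy
operator which preserves the spaces of all degrees and gains the full
number of derivatives in $L^q$, $1<q<\infty$. It provides commuting
projections, discrete potentials, and error estimates whose constants
depend on neither the mesh size nor the degree.
\end{abstract}

\maketitle

\section{Introduction}

The stability of a mixed finite element method is usually traced to a
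differential complex. One asks that the discrete spaces form a
subcomplex, and that there be bounded projections onto them which commute
with the differential operators \cite{AFW}. For linear elasticity in
three dimensions the complex is
\begin{equation}\label{elas}
C^\infty(\Omega;\R^3)\xrightarrow{\ \epsilon\ }C^\infty(\Omega;\Sym)
\xrightarrow{\curl\curl^*}C^\infty(\Omega;\Sym)
\xrightarrow{\div}C^\infty(\Omega;\R^3)\to0,
\end{equation}
where $\Sym$ denotes the symmetric matrices. It is one of a large family,
known as Bernstein--Gelfand--Gelfand (BGG) complexes \cite{AH}. In this
paper we ask whether these complexes can be discretized with bounds that
are independent of the polynomial degree as well as of the mesh size.
Such bounds are what the $p$ and $hp$ versions of the finite element
method require.

Polynomial elements for the plane elasticity complex were found by Arnold
and Winther \cite{AW}. Arnold, Awanou, and Winther \cite{AAW} constructed
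stable tetrahedral stress elements of every order, and embedded the lowest
order one in a discrete version of \eqref{elas}. Simpler stress elements
followed \cite{HZ}, and then complete complexes on general meshes
\cite{CH1,CH2} and on Alfeld splits \cite{CGGH,GH}. Local bounded
commuting projections for complexes of this kind are given in \cite{HLL}.
In these works the degree is fixed. Bounds independent of the degree are
known for the three-dimensional de Rham complex, where they rest on
polynomial extension operators \cite{DGS,DV}, and for a Stokes complex in
the plane \cite{AP}. The closest result to ours is that of Aznaran, Hu,
and Parker \cite{AHP}, who obtained them for the elasticity complex in
two dimensions. We know of no such bounds for the whole complex
\eqref{elas}. Here we prove them for \eqref{elas} and for a general class
of complexes in any dimension.

We describe the result. Consider a complex of constant coefficient
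operators $D=D^i$ on $\R^n$, where $D^i$ is homogeneous of order $m_i$.
Assume that it is exact on polynomials, except for a finite dimensional
kernel at the first place. We discretize it by spaces $X_p^i$ of
piecewise polynomials with extra smoothness on the subsimplices of the
mesh, where $p\ge p_0$ is the degree of the first space. We construct
local operators $H$ and $W$, which do not depend on $p$, such that
\begin{equation}\label{homotopy}
u=DHu+HDu+Wu,
\end{equation}
and which have the following two properties:
\begin{itemize}
\item $H$ maps $X_p^i$ into $X_p^{i-1}$ for every $p\ge p_0$, and $W$
takes its values in the lowest order space $X^i_{p_0}$.
\item $H$ gains $m_{i-1}$ derivatives in $L^q$, $1<q<\infty$, uniformly
over shape regular meshes.
\end{itemize}
Thus $H$ does for piecewise polynomials on a mesh what the regularized
Poincar\'e operators of \cite{CM,CapHu} do for polynomials on a convex
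set. From \eqref{homotopy} we obtain commuting projections $\Pi_p$ onto
$X_p^i$ with
\begin{equation}\label{intro-est}
\|u-\Pi_pu\|_0\le C\Bigl(\inf_{v\in X_p^i}\|u-v\|_0
+\Bigl(\frac hp\Bigr)^{m_i}\inf_{g\in X_p^{i+1}}\|Du-g\|_0\Bigr),
\end{equation}
where $C$ is independent of $h$ and $p$. An estimate of similar form for
Raviart--Thomas elements is proved in \cite{DV}.

The difficulty is that the spaces are defined by matching derivatives on
vertices, edges, and other small faces, and the norms do not control
these derivatives. We solve a local problem at each face and glue the
solutions in a double complex. To keep the local solutions bounded, we
pair the Taylor data on a face with a differential form on a cone over
that face. The gluing uses Hardy inequalities which fail in $L^2$. We
therefore work in $L^q$ with irrational $q$, and reach $q=2$ by
interpolation once the operator has been assembled.

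Several tools are borrowed. The cones, the averages that lower the form
degree, and the rational cutoffs are adapted from the bubble transform of
Falk and Winther \cite{FW1,FW2}, which concerns the standard de Rham
elements. Averaging over affine maps is the classical device of
polynomial lifting \cite{MS,PS}. The passage through a twisted de Rham
complex is the BGG construction \cite{AH,CapHu}, and the use of a double
complex follows Weil's proof of the de Rham theorem.

The elements are smoother than those of \cite{AAW,HZ}, and their lowest
degree is high: for \eqref{elas} we have $p_0=25$. They are not meant to
compete with low order methods, and the theorem concerns their behavior
as $p$ grows. We do not treat essential boundary conditions, and we do
not claim that $\Pi_p$ is bounded in $L^2$ alone.

Section~\ref{prelim} describes the class of complexes. In
Section~\ref{spaces} we define the finite element spaces, state the main
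theorem, and deduce \eqref{intro-est}. The proof of the main theorem
occupies the next three sections. Section~\ref{single} contains the
estimates on one simplex, Section~\ref{gluing} the gluing procedure, and
Section~\ref{construction} the construction of $H$. We return to
elasticity in Section~\ref{elasticity}.

\section{Notation and preliminaries}\label{prelim}

Let $\Omega\subset\R^n$, $n\ge2$, be a bounded Lipschitz polyhedron, and
let $\T_h$ be a shape regular simplicial triangulation of $\Omega$. An
element $K\in\T_h$ has diameter $h_K$, and $h=\max h_K$. We do not assume
quasi-uniformity. A \emph{face} is a nonempty subsimplex of an element,
of any dimension, and we identify it with its set of vertices. The hat
function of a vertex $v$ is $\lambda_v$. On a given element we regard it
as a barycentric coordinate.

The patch $\omega_K$ consists of a number of layers of elements around
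$K$. This number depends only on $n$, and may increase from one estimate
to the next. Constants may depend on $\Omega$, the shape constant, the
complex, the integers $r_j$ of Section~\ref{spaces}, and the Sobolev
exponents in use. They never depend on $p$, or on the mesh in any other
way.

The norm and seminorm of $H^s$ are $\|\cdot\|_s$ and $|\cdot|_s$. For a
negative integer $s$, the space $W^{s,q}$ consists of the sums of
derivatives of order at most $-s$ of $L^q$ functions, with the quotient
norm. We shall use \emph{local extension}: after a dilation which makes
$h_K=1$, each $u\in W^{s,q}(\Omega)$, $s\ge0$, agrees on $\omega_K$ with
a function on $\R^n$ whose norm is bounded by that of $u$ on a larger
patch. To obtain it, multiply by a cutoff function and apply Stein's
extension theorem \cite{Stein}.

\subsection{The complexes}
Let $V^0,\dots,V^n$ be finite dimensional Euclidean spaces, and let
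$\P(V^i)$ denote the polynomials on $\R^n$ with values in $V^i$. For
$i<n$ let $D=D^i$ be a constant coefficient operator from $V^i$-valued to
$V^{i+1}$-valued fields, homogeneous of order $m_i\ge1$, and put $D^n=0$.
Our only hypothesis is that
\begin{equation}\label{polyexact}
0\to\TT\to\P(V^0)\xrightarrow{D}\P(V^1)\xrightarrow{D}\cdots
\xrightarrow{D}\P(V^n)\to0
\end{equation}
is exact, with $\dim\TT<\infty$. For \eqref{elas} this is shown in
\cite[Section~2]{AAW}, and $\TT$ is the space of rigid motions. In
general \eqref{polyexact} follows, by Taylor expansion, from exactness for
smooth fields on a ball. So the de Rham complex is included, and so are
the elasticity, Hessian, divdiv, and conformal deformation complexes of
\cite{AH}. We write
\[
H(D^i)=\{\,u\in L^2(\Omega;V^i)\mid Du\in L^2(\Omega;V^{i+1})\,\}.
\]

It is convenient to give each component of a field an integer
\emph{weight}. The components in $V^i$ have weight
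$w_i=m_0+\dots+m_{i-1}$, with $w_0=0$. A constant coefficient operator is
\emph{graded} if its block from weight $w$ to weight $w'$ is homogeneous
of order $w'-w$, and is zero when $w'<w$. A polynomial field has
\emph{level} $p$ if its components of weight $w$ have degree at most
$p-w$. Graded operators, such as $D$, preserve the level.

\subsection{The twisted de Rham complex}
Write $\TT=\TT_0\oplus\dots\oplus\TT_{\bar g}$, where $\TT_g$ consists of
homogeneous polynomials of degree $g$. The partial derivatives restrict
to commuting maps $B_j:\TT_g\to\TT_{g-1}$. On differential forms with
values in $\TT$ define
\begin{equation}\label{twist}
B=\sum_j\dd x_j\wedge B_j,\qquad
\dd_B=\dd-B=e^{x\cdot B}\,\dd\,e^{-x\cdot B},
\end{equation}
where $x\cdot B=\sum x_jB_j$. We give the components in
$\Lambda^i\otimes\TT_g$ the weight $i+g$. Then $\dd_B$ is graded.

\begin{lemma}\label{retract}
There are graded operators $\alpha$, from $V^i$-valued fields to
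$\TT$-valued $i$-forms, and $\beta$, in the opposite direction, with
\[
\dd_B\alpha=\alpha D,\qquad D\beta=\beta\,\dd_B,\qquad \beta\alpha=I.
\]
In particular, $w_i\le i+\bar g$.
\end{lemma}

\begin{proof}
Grade polynomial fields by degree plus weight. The graded dual of
$\P(V^i)$ is a free module over $\R[\xi_1,\dots,\xi_n]$, where $\xi_j$
acts as the transpose of $\partial_j$. Under this duality, graded
operators correspond to module maps of degree zero. The dual of
\eqref{polyexact} is a graded free resolution of $\TT^*$, and it is
minimal because all $m_i\ge1$.

By \eqref{twist}, the complex of polynomial forms with the differential
$\dd_B$ is exact, except for the kernel
$\{e^{x\cdot B}\tau\mid\tau\in\TT\}$. On this kernel $\partial_j$ acts as
$B_j$. So the dual complex is a second graded free resolution of $\TT^*$.
The minimal free resolution of a module is a direct summand of every free
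resolution \cite[Theorem~20.2]{Eisenbud}. The transposes of the
projection and the inclusion are $\alpha$ and $\beta$.
\end{proof}

We use the following result of Costabel and McIntosh
\cite[Sections~3 and~4]{CM}. On a bounded Lipschitz domain there are
operators $R$ and $M$ on differential forms with $\dd R+R\dd=I-M$, such
that $R:H^s\to H^{s+1}$ is bounded for all $s$ and $M$ is infinitely
smoothing. On a simplex one may take for $R$ the regularized Poincar\'e
operator. Then $R:W^{s,q}\to W^{s+1,q}$ is bounded for all integers $s$
and $1<q<\infty$, and $R$ raises the degree of a polynomial by at most
one. Moreover, $M$ is then a weighted mean on $0$-forms and vanishes on
all other forms. The next lemma transfers this to $D$; compare
\cite{CapHu}.

\begin{lemma}\label{poincare}
\begin{enumerate}
\item On each element $K$ there are operators $\kappa$ and $P$ with
$D\kappa+\kappa D=I-P$. Here $P$ is a projection onto $\TT$ for $i=0$,
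and $P=0$ for $i\ge1$. Both preserve each level $p\ge n+\bar g$. For any
integer $\sigma$, both are bounded when a component of weight $w$ is
measured in $W^{\sigma-w,q}(K)$.
\item The polynomials are dense in $H(D^i)$.
\end{enumerate}
\end{lemma}

\begin{proof}
The operator $N=I-\dd_BR-R\dd_B=M+BR+RB$ commutes with $\dd_B$. Put
\[
\kappa=\beta R(I+N+\dots+N^{\bar g})\alpha,\qquad
P=\beta N^{\bar g+1}\alpha.
\]
Then $D\kappa+\kappa D=I-P$. On $K$, each factor is bounded in the stated
norms and preserves the level. Since $BR+RB$ lowers $g$, every nonzero
term in the expansion of $N^{\bar g+1}$ contains $M$. On $K$ this gives
$P=0$ for $i\ge1$. For $i=0$ we then have $DP=PD=0$ and $P=I-\kappa D$,
which proves (1).

On $\Omega$ the same expansion shows that $P$ is smoothing. Hence each
$u\in H(D^i)$ is the sum of $D\kappa u\in DH^{m_{i-1}}$ and
$\kappa Du+Pu\in H^{m_i}$. The polynomials are dense in these Sobolev
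spaces, and (2) follows.
\end{proof}

\section{The finite element complexes}\label{spaces}

Fix integers $r_0,\dots,r_{n-1}$ with
\begin{equation}\label{rcond}
r_{n-1}\ge n+\bar g,\qquad r_j\ge2r_{j+1}-1,
\end{equation}
and put $p_0=2r_0-1$. For a face $F$ of dimension less than $n$ write
$r_F=r_{\dim F}$. A polynomial \emph{vanishes to order} $r$ on $F$ if its
derivatives of order less than $r$ vanish there. A polynomial field is
\emph{flat} on $F$ if, for every face $G\subset F$, its components of
weight $w$ vanish to order $r_G-w$ on $G$. On an element, only the zero
field is called flat. Graded operators preserve flatness.

For $p\ge p_0$ let $X_p^i$ be the space of $V^i$-valued fields $u$ such
that $u|_K$ is a polynomial of degree at most $p-w_i$ for each
$K\in\T_h$, and
\[
u|_K-u|_{K'}\ \text{ is flat on }K\cap K'
\quad\text{whenever }K\cap K'\ne\emptyset.
\]
Each component of $u$ is a superspline. The second condition in
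\eqref{rcond} and the value of $p_0$ are those under which Hu, Lin, and
Wu \cite{HLW} construct degrees of freedom for smooth elements in any
dimension. Since $X_p^i\subset W^{r_{n-1}-w_i,\infty}(\Omega;V^i)$ and
$r_{n-1}\ge w_n$, we have a conforming complex
\begin{equation}\label{fecomplex}
X_p^0\xrightarrow{D}X_p^1\xrightarrow{D}\cdots\xrightarrow{D}X_p^n\to0.
\end{equation}
We write $X^i=\bigcup_pX_p^i$. The following theorem is our main result.
It is proved in Section~\ref{construction}.

\begin{theorem}\label{main}
There are linear operators $H$ and $W$, defined on $L^q(\Omega;V^i)$ for
$1<q<\infty$ and independent of $p$ and $q$, with the following
properties. For $i=0$ the operator $H$ is zero.
\begin{enumerate}
\item $HX_p^i\subset X_p^{i-1}$ for all $p\ge p_0$, and $W$ takes its
values in $X_{p_0}^i$.
\item If $u\in H(D^i)$, then $u=DHu+HDu+Wu$ and $DWu=WDu$.
\item Let $m=m_{i-1}$ and let $s$ be an integer with
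$0\le s\le r_{n-1}-w_i$. Then $H$ maps $W^{s,q}(\Omega)$ into
$W^{s+m,q}(\Omega)$, and for $K\in\T_h$,
\[
\sum_{k=0}^{s+m}h_K^{k-m}\|\nabla^kHu\|_{L^q(K)}
+\sum_{k=0}^{s}h_K^{k}\|\nabla^kWu\|_{L^q(K)}
\le C\sum_{k=0}^sh_K^k\|\nabla^ku\|_{L^q(\omega_K)}.
\]
\end{enumerate}
\end{theorem}

We also need an approximation result which makes no reference to $D$. Its
proof is at the end of Section~\ref{gluing}.

\begin{lemma}\label{approx}
Let $p\ge p_0$, and let $t$ be an integer with $0\le t\le p-w_i+1$. For
each $u\in H^t(\Omega;V^i)$ there is a $u_h\in X_p^i$ with
\[
|u-u_h|_{k,K}\le C(h_K/p)^{t-k}|u|_{t,\omega_K},
\qquad 0\le k\le t,\quad K\in\T_h.
\]
\end{lemma}

For $u\in L^2(\Omega;V^i)$ let $e_p(u)$ be the $L^2$ distance from $u$ to
$X_p^i$.

\begin{theorem}\label{projections}
For $p\ge p_0$, the inclusions $X_p^i\subset H(D^i)$ induce isomorphisms
in cohomology. There are projections $\Pi_p$ of $H(D^i)$ onto $X_p^i$
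such that $D\Pi_p=\Pi_pD$ and
\begin{align}
\|u-\Pi_pu\|_0&\le C\bigl(e_p(u)+(h/p)^{m_i}e_p(Du)\bigr),\label{est1}\\
\|D(u-\Pi_pu)\|_0&\le Ce_p(Du).\label{est2}
\end{align}
In particular, the $\Pi_p$ are bounded in $H(D^i)$ uniformly in $h$ and
$p$.
\end{theorem}

\begin{proof}
By Theorem~\ref{main}, $W$ is a homotopy inverse of the inclusion. This
gives the first statement.

For $i<n$ and $m=m_i$, let $Q$ be the orthogonal projection of
$H^m(\Omega;V^i)$ onto $X_p^i$ in the norm
\[
\|v\|_*^2=|v|_m^2+\sum_K(p/h_K)^{2m}\|v\|_{0,K}^2.
\]
Lemma~\ref{approx} gives $\|(I-Q)v\|_*\le C|v|_m$. For
$g\in L^2(\Omega;V^{i+1})$ we have $|Hg|_m\le C\|g\|_0$, and $(I-Q)H$
vanishes on $X_p^{i+1}$. Therefore
\begin{equation}\label{QH}
\|(I-Q)Hg\|_*\le Ce_p(g).
\end{equation}
Define $\Pi_p=DQH+QHD+W$. This operator maps into $X_p^i$ and commutes
with $D$, and
\[
I-\Pi_p=D(I-Q)H+(I-Q)HD.
\]
Now \eqref{QH} gives \eqref{est1}, which also shows that $\Pi_p$ is the
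identity on $X_p^i$. Finally, \eqref{est2} is \eqref{est1} applied to
$Du$.
\end{proof}

The discrete Poincar\'e inequality holds with the full gain of
regularity.

\begin{corollary}\label{potential}
If $f\in X_p^{i+1}\cap DH(D^i)$, then $f=Du_h$ for some $u_h\in X_p^i$
with $\|u_h\|_{m_i}\le C\|f\|_0$.
\end{corollary}

\begin{proof}
First apply Theorem~\ref{main} on one fixed mesh of $\Omega$. It gives
$f=DHf+Wf$, where $Wf$ lies in the finite dimensional space $DX^i_{p_0}$
of that mesh. Hence $f=Du$ with $\|u\|_{m_i}\le C\|f\|_0$.

Now return to $\T_h$. Let $v\in X_p^i$ be the approximation of $u$ from
Lemma~\ref{approx} with $t=m_i$, and put
\[
u_h=v+H(f-Dv)+W(u-v)=u-DH(u-v).
\]
The first expression lies in $X_p^i$, and Theorem~\ref{main}(3) bounds
it as required. The second shows that $Du_h=f$.
\end{proof}

\section{Polynomial fields on a single simplex}\label{single}

Until the last step of the proof of Theorem~\ref{main}, the exponent
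$q\in(1,\infty)$ is \emph{irrational}, and $\sigma$ is an integer with
$0\le\sigma\le r_{n-1}$. A component of weight $w$ is always measured
with the smoothness index $\sigma-w$. All constructions are local. They
are compatible with dilations if a component of weight $w$ is scaled by
the $w$th power of the dilation factor. So in the estimates we assume
that the elements involved have diameter comparable to one.

We call a linear map \emph{admissible} if it preserves each level
$p\ge p_0$, and if each norm or seminorm of its output near an element $K$
is bounded by a finite sum of norms or seminorms of its input in
$\omega_K$. The definitions of our maps will not involve $p$, $q$, or
$\sigma$.

\subsection{Weighted seminorms}
Let $F$ be a proper face of an element $K$. The function
$\rho_F=1-\sum_{v\in F}\lambda_v$ is comparable on $K$ to the distance
from the affine hull of $F$. We also put $\rho_\emptyset=1$. For an
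integer $s$, let $\cW_F^s(K)$ be the space of polynomials with the
seminorms
\[
\|\rho_F^{(k-s)_+}\nabla^ku\|_{L^q(K)},\qquad k=0,1,2,\dots.
\]
For $s\ge0$ these control the norm of $W^{s,q}(K)$. If $\mu$ is an affine
function which vanishes on $F$, then the maps
\begin{equation}\label{rules}
\partial_j:\cW_F^s\to\cW_F^{s-1},\qquad
u\mapsto\mu u:\cW_F^s\to\cW_F^{s+1}
\end{equation}
are bounded, as one sees from the definition and the Leibniz rule.

Fix a vertex $a$ of $K$ outside $F$. For $G\subset F$, possibly empty,
let $\pi_G$ be the affine map which fixes the vertices of $G$ and sends
the other vertices of $K$ to $a$. Then $u\circ\pi_G$ depends only on
$\lambda_G=(\lambda_v)_{v\in G}$.

\begin{lemma}\label{restrict}
For every real $t$ and every polynomial $u$,
\[
\|\rho_G^t\,u\circ\pi_G\|_{L^q(K)}\le C\sum_{j=0}^n
\|\rho_G^{t+j}\nabla^ju\|_{L^q(K\cap\{\rho_G\le2\rho_F\})}.
\]
Hence $u\mapsto u\circ\pi_G$ is bounded from $\cW_F^s$ to $\cW_G^s$ if
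$G\neq\emptyset$.
\end{lemma}

\begin{proof}
At a point $y\in\pi_GK$ we have $\rho_F=\rho_G=:\rho$. For small $c$, the
set $K\cap\{|x-y|<c\rho\}$ lies in $\{\rho_G\le2\rho_F\}$, and $\rho_G$
is comparable to $\rho$ on it. The scaled Sobolev inequality gives
\[
|u(y)|^q\le C\sum_{j=0}^n\rho^{jq-n}
\int_{K\cap\{|x-y|<c\rho\}}|\nabla^ju|^q\,dx.
\]
For $G=\emptyset$ this is the claim. Otherwise let $g=\dim G$. The fiber
of $\pi_G$ over $y$ has volume proportional to $\rho^{n-g-1}$. Multiply
by $\rho^{tq+n-g-1}$ and integrate over $y$. A given $x$ is involved only
for a set of $y$ of measure at most $C\rho_G(x)^{g+1}$, and the
inequality follows. For the last statement, apply it to the derivatives
of $u$.
\end{proof}

The next lemma is the only place where we use that $q$ is irrational.

\begin{lemma}\label{hardy}
If the polynomial $u$ vanishes to order $s\ge0$ on a proper face $G$ of
$K$, then
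\[
\|\rho_G^{-j}\nabla^{s-j}u\|_{L^q(K)}\le C\|u\|_{W^{s,q}(K)},
\qquad0\le j\le s.
\]
\end{lemma}

\begin{proof}
Let $l=n-\dim G$ and $\rho=\rho_G$. Note that $jq\ne l$. If $jq<l$,
extend $u$ to a compactly supported function in $W^{s,q}(\R^n)$, and
apply the classical Hardy inequality $j$ times in the $l$ variables
normal to $G$.

If $jq>l$, fix $v_0\in G$ and let $X=\sum_{v\notin G}\lambda_v(v-v_0)$.
Then $\div X=l$, $X\cdot\nabla\rho=\rho$, and $|X|\le C\rho$. The field
$X$ points outward on $\{\lambda_{v_0}=0\}$ and is tangent to the rest of
$\partial K$. Let $f$ be a derivative of $u$ of order $s-j$, so that
$f=O(\rho^j)$. The divergence theorem for $\rho^{-jq}|f|^qX$ gives
\[
(jq-l)\int_K\rho^{-jq}|f|^q\le C\int_K\rho^{1-jq}|f|^{q-1}|\nabla f|.
\]
Hence $\|\rho^{-j}f\|_{L^q}\le C\|\rho^{1-j}\nabla f\|_{L^q}$, and we
conclude by induction on $j$.
\end{proof}

\subsection{Averages over affine maps}

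\begin{lemma}\label{average}
Let $\Phi(x,z)\in\R^n$ be affine in $x$ and affine in
$z=(z_1,\dots,z_N)\in(\R^n)^N$, with bounded coefficients, and let
$\theta\in C_c^\infty((\R^n)^N)$. Suppose that, for $x\in K$ with
$\rho=\rho_F(x)>0$ and $z\in\operatorname{supp}\theta$,
\begin{enumerate}
\item $\Phi(x,z)$ lies in an open set $\omega$, and
$|\Phi(x,z)-x|\le C\rho$;
\item for some $j=j(x)$, $\partial\Phi/\partial z_j=tI$ with
$t\ge\rho/C$.
\end{enumerate}
Then for each integer $s$ and multi-index $\gamma$, the seminorms of
$\cW_F^{s-|\gamma|}(K)$ of
\[
f(x)=\int(\partial^\gamma u)(\Phi(x,z))\,\theta(z)\,dz
\]
are bounded by $C\|u\|_{W^{s,q}(\omega)}$.
\end{lemma}

\begin{proof}
By (2), the integral pairs $u$ with a test function in $\omega$. So we
may differentiate and integrate by parts in the sense of distributions. A
derivative of $f$ of order $k$ is a sum of integrals of the same kind,
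with $|\gamma|+k$ derivatives on $u$.

Let $s\ge0$. We integrate by parts $e=(|\gamma|+k-s)_+$ times in $z_j$,
each time at the cost of a factor $C/\rho$. Taking $\Phi$ as integration
variable in place of $z_j$, we get
\[
\rho^e|\nabla^kf(x)|\le C\rho^{-n}
\int_{\omega\cap\{|y-x|\le C\rho\}}|\nabla^{|\gamma|+k-e}u(y)|\,dy.
\]
Since $|\gamma|+k-e\le s$, the Hardy--Littlewood maximal theorem gives
the bound. If $s<0$, write $u$ as a sum of derivatives of $L^q$ functions
and use the case $s=0$.
\end{proof}

Let $K$ and $K'$ be elements, possibly equal, with a common proper face
$F$. For each vertex $b$ of $K$ outside $F$, choose a smooth $\theta_b$,
supported in the inscribed ball of $K'$ shrunk by one half, such that
$\int\theta_bf=f(b)$ for all polynomials $f$ of degree at most $r_0$.
This can be done with uniform bounds. Define the \emph{transfer} from
$K'$ to $K$ along $F$ by
\[
Tu(x)=\int u\Bigl(\sum_{v\in F}\lambda_v(x)v
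+\sum_{b\notin F}\lambda_b(x)z_b\Bigr)\prod_b\theta_b(z_b)\,dz,
\]
using the barycentric coordinates of $K$. It acts on fields
componentwise.

\begin{lemma}\label{transfer}
The transfer does not raise the degree, and it reproduces polynomials of
degree at most $r_0$. The difference $Tu-u$ vanishes to order $r_0$ on
$F$. For every integer $s$, $T$ is bounded into $\cW_F^s(K)$, both from
$W^{s,q}(K')$ and from $\cW_{F'}^s(K')$ when $F\subset F'\subsetneq K'$.
\end{lemma}

\begin{proof}
The argument $\Phi$ of $u$ is affine in $x$, so the degree is not raised.
Fix $v_0\in F$ and write $\Phi=x_F+\sum_b\lambda_b(z_b-v_0)$, where $x_F$
lies in the affine hull of $F$ and does not depend on $z$. In the Taylor
expansion of $u(\Phi)$ about $x_F$, the terms of order at most $r_0$ in
the $\lambda_b$ have degree at most $r_0$ in each $z_b$. For these terms
the integration replaces $z_b$ by $b$, and hence $\Phi$ by $x$. This
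proves the algebraic statements.

The first bound is Lemma~\ref{average}, because
$\lambda_b\ge\rho_F/n$ for some $b$. For the second, note that
$\rho_{F'}(\Phi)=\sum_b\lambda_b\rho_{F'}(z_b)$ is comparable to
$\rho_F(x)$. So $\rho_F^{t}|\nabla^kTu|$ is bounded by a multiple of the
maximal function of $\rho_{F'}^{t}|\nabla^ku|1_{K'}$.
\end{proof}

\subsection{A cutoff which preserves the degree}

\begin{lemma}\label{cutoff}
Let $F$ be a common proper face of $K$ and $K'$. Consider the scalar
polynomials $u$ of weight $w$, $0\le w\le\sigma$, which are flat on every
proper face of $F$. There is an admissible map $C_F$ on this space, from
$W^{\sigma-w,q}(K')$ to $W^{\sigma-w,q}(K)$, such that $C_Fu-u$ is flat
on $F$, and $C_Fu$ is flat on every face of $K$ which does not contain
$F$.
\end{lemma}

\begin{proof}
In this proof we write $r_j$ for $r_j-w$, and $s=\sigma-w$. Then
$r_j\ge r_{j+1}\ge s$ and $r_j\ge2r_{j+1}-1$, and the degrees to be
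preserved are at least $2r_0-1$. For $G\subsetneq F$ put
$r_G^+=r_{\dim G+1}$, with $r_\emptyset^+=r_0$. We write $\ord_L$ for the
order of vanishing along the affine hull of a face $L$. It is additive on
products, and so it extends to rational functions.

\emph{Reduction.} Replacing $u$ by $Tu$, we may assume that $u$ is
bounded in $\cW_F^s(K)$. Let $\mu$ be the barycentric coordinates of the
vertices outside $F\cup\{a\}$. Then $(\lambda_F,\mu)$ are affine
coordinates, and we expand
\[
u=\sum_\nu\mu^\nu\psi_\nu(\lambda_F).
\]
For $L\subset F$, each term vanishes on $L$ to at least the same order as
$u$. So the terms with $|\nu|\ge r_F$ are flat on $F$, and we discard
them. Consider a remaining coefficient $\psi=\psi_\nu$, and let
$b=|\nu|$ and $t=s-b$. By \eqref{rules} and Lemma~\ref{restrict}, $\psi$
is bounded in $\cW_F^t$. Also
\begin{equation}\label{flatpsi}
\ord_L\psi\ge r_L-b,\qquad\emptyset\ne L\subsetneq F.
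\end{equation}

Let $I_G$ be the $r_G^+$th power of the ideal generated by the
$\lambda_v$, $v\in F\setminus G$. We shall subtract from $\psi$
polynomials $c(\lambda_F)$ with
\begin{equation}\label{flatc}
\ord_Lc\ge r_L-b,\qquad\emptyset\ne L\subset F,
\end{equation}
until the result $\tilde\psi_\nu$ lies in $I_G$ for all $G\subsetneq F$,
including $G=\emptyset$. We then set $C_Fu=\sum\mu^\nu\tilde\psi_\nu$. By
\eqref{flatc}, $C_Fu-u$ is flat on $F$, so $C_Fu$ is flat on the proper
faces of $F$. If $L$ neither contains $F$ nor lies in $F$, put
$G=L\cap F$. Then $\dim L>\dim G$ and $\ord_LC_Fu\ge r_G^+\ge r_L$, as
required.

\emph{The corrections.} We treat the sets $G\subsetneq F$ in order of
increasing size. Given the current $\psi$, expand
$\psi=\sum_\gamma\lambda_{F\setminus G}^\gamma\,\phi_\gamma(\lambda_G)$,
and put
\[
\tau=\frac1{\rho_G}\sum_{v\in F\setminus G}\lambda_v,
\qquad\text{so that}\quad1-\tau=\frac{\rho_F}{\rho_G}.
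\]
For $j<r_G^+$, Hermite interpolation provides a polynomial $\chi_j$ of
degree at most $2r_G^+-1-j-b$ such that $\chi_j-1$ is divisible by
$\tau^{r_G^+-j}$ and $\chi_j$ is divisible by $(1-\tau)^{r_G^+-b}$. We
subtract from $\psi$ the functions
\[
c=\lambda_{F\setminus G}^\gamma\,\phi_\gamma(\lambda_G)\,\chi_j(\tau),
\qquad j=|\gamma|<r_G^+.
\]
If $G\ne\emptyset$, then $\phi_\gamma$ is divisible by $\rho_G^{r_G-b-j}$,
by \eqref{flatpsi}, and $r_G-b-j\ge\deg\chi_j$. So $c$ is a polynomial of
degree at most $\deg\psi$. If $G=\emptyset$, then $c$ is a polynomial of
degree at most $2r_0-1-b$. In both cases the level is preserved.

The new $\psi$ lies in $I_G$, by the first property of $\chi_j$. Let $G'$
be a set treated earlier. The ideal $I_{G'}$ is generated by monomials,
so it contains each term $\lambda_{F\setminus G}^\gamma\phi_\gamma$. It
consists of the polynomials which vanish to a given order on the subspace
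$\lambda_{F\setminus G'}=0$, and $\rho_G$ is not identically zero there.
Hence $c\in I_{G'}$, and the earlier conditions persist.

We verify \eqref{flatc}, which also preserves \eqref{flatpsi}. If
$L\subset G$, then $\ord_L\tau=0$, and each term
$\lambda_{F\setminus G}^\gamma\phi_\gamma$ satisfies \eqref{flatpsi}. If
$L\not\subset G$, then $\ord_L\rho_G=0$ and $\ord_L\rho_F=1$, so
\[
\ord_L\chi_j(\tau)\ge r_G^+-b.
\]
This suffices when $L\supsetneq G$. In the remaining case $G'=G\cap L$ is
a proper subset of both $G$ and $L$. It has been treated already, so
$\ord_L\phi_\gamma\ge r_{G'}^+-j\ge r_L-j$. Since $j<r_G^+$, the sum of
the last two bounds gives \eqref{flatc}.

\emph{Bounds.} On the set $\{\rho_G\le2\rho_F\}$, the functions
$\rho_G^{k-t}\nabla^k\psi$ are bounded in $L^q$ for all $k\ge0$. For
$k\ge t$, or for $G=\emptyset$, this follows from the bound in $\cW_F^t$.
Otherwise it follows from Lemma~\ref{hardy}, since $r_G-b\ge t$. By
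Lemma~\ref{restrict}, the functions $\rho_G^{k+j-t}\nabla^k\phi_\gamma$
are therefore bounded in $L^q(K)$. On $K$ we have
\[
|\nabla^k(\lambda_{F\setminus G}^\gamma\chi_j(\tau))|\le C\rho_G^{j-k}.
\]
Hence $\rho_G^{k-t}\nabla^kc$ is bounded in $L^q(K)$ for all $k$. Because
$\rho_F\le\rho_G\le1$, it follows that $c$ is bounded in $\cW_F^t$. So
the same is true of $\tilde\psi_\nu$, and \eqref{rules} bounds $C_Fu$ in
$\cW_F^s$.
\end{proof}

\section{Gluing polynomial fields}\label{gluing}

For each face $F$ choose an element $K_F\supset F$. A \emph{$k$-flag} is
a chain of faces $\varphi=(F_0\supsetneq\dots\supsetneq F_k)$. Let
$\cC^{k,i}$ be the space of families $c=(c_\varphi)$ of fields in
$\P(V^i)$, indexed by the $k$-flags. We measure $c_\varphi$ in
$W^{\sigma-w_i,q}(K_{F_k})$. We write $c\equiv c'$ if each
$c_\varphi-c'_\varphi$ is flat on the last face of $\varphi$.

For $c\in\cC^{k-1,i}$ and a $k$-flag $\varphi$ define
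\begin{equation}\label{delta}
(\delta c)_\varphi=\sum_{j=0}^{k-1}(-1)^jc_{\varphi\setminus F_j}
+(-1)^kTc_{\varphi\setminus F_k},
\end{equation}
where $T$ is the transfer from $K_{F_{k-1}}$ to $K_{F_k}$ along $F_k$.
This map is admissible when $w_i\le\sigma$. Modulo flat fields $T$ is the
identity. Hence $\delta$ respects $\equiv$, and $\delta\delta\equiv0$ and
$\delta D\equiv D\delta$. We put
\[
\cC^j=\bigoplus_{k+i=j}\cC^{k,i},\qquad
\partial=\delta+(-1)^kD\ \text{ on }\cC^{k,i},
\]
so that $\partial\partial\equiv0$. For a piecewise polynomial $u$ define
$\iota u\in\cC^{0,i}$ by $(\iota u)_{(F)}=u|_{K_F}$. A family
$c\in\cC^{0,i}$ satisfies $\delta c\equiv0$ if and only if
$c\equiv\iota u$ for some $u\in X^i$. In that case $u|_K=c_{(K)}$.

We work with the polynomials themselves, and not with their classes modulo
flat fields, because the norms do not control the classes. The map in the
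next lemma need not respect $\equiv$.

\begin{lemma}\label{rows}
Let $k\ge1$ and $w_i\le\sigma$. There is an admissible map $\Gamma$ from
$\{c\in\cC^{k,i}\mid\delta c\equiv0\}$ to $\cC^{k-1,i}$ such that
$\delta\Gamma c\equiv c$.
\end{lemma}

\begin{proof}
We proceed in stages $j=0,\dots,n-1$. At stage $j$ we assume that
$\delta c\equiv0$, and that each $c_\varphi$ is flat on all faces of
dimension less than $j$ of the last face of $\varphi$. For a
$(k-1)$-flag $\varphi'$ with last face $F$, put
\[
b_{\varphi'}=(-1)^k\sum_{G\subsetneq F,\ \dim G=j}C_G\,c_{(\varphi',G)},
\]
where $C_G$ is the cutoff of Lemma~\ref{cutoff} from $K_G$ to $K_F$.

Let $\varphi$ be a $k$-flag and $G\subset F_k$ a face of dimension $j$.
Modulo fields flat on $G$, we have
$b_{\varphi'}=(-1)^kc_{(\varphi',G)}$ if $G\subsetneq F$, and
$b_{\varphi'}=0$ if $G=F$. If $G=F_k$, it follows at once that
$(\delta b-c)_\varphi$ is flat on $G$. If $G\subsetneq F_k$, then
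$(\delta b-c)_\varphi$ agrees modulo such fields with
$(-1)^k(\delta c)_{(\varphi,G)}$, and so it is again flat on $G$.
Moreover, $(\delta b)_\varphi$ is flat on the faces of $F_k$ of dimension
less than $j$. So $c-\delta b$ satisfies the assumption of stage $j+1$.

Since $k\ge1$, the last face of a $k$-flag has dimension less than $n$.
After the final stage the remainder is therefore $\equiv0$. We let
$\Gamma c$ be the sum of the families $b$.
\end{proof}

\begin{lemma}\label{descent}
Let $w_j\le\sigma$. Consider the space of $z\in\cC^j$ such that
$\partial z\equiv\iota f$ for some $f\in X^{j+1}$. On this space there
are admissible maps $\cE$, into $X^j$, and $\cF$, into $\cC^{j-1}$, with
\[
z\equiv\iota\cE z+\partial\cF z,\qquad D\cE z=f.
\]
\end{lemma}

\begin{proof}
Let $z_k$ be the part of $z$ in $\cC^{k,j-k}$. Suppose that $k\ge1$ and
that $z_l=0$ for $l>k$. Then $\delta z_k\equiv0$. We replace $z$ by
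$z-\partial\Gamma z_k$ and discard its part in $\cC^{k,j-k}$, which is
$\equiv0$. The relation $\partial z\equiv\iota f$ is preserved. After
doing this for $k=j,\dots,1$, we are left with $z_0$ such that
$\delta z_0\equiv0$ and $Dz_0\equiv\iota f$. Define $\cE z$ by
$z_0\equiv\iota\cE z$, and let $\cF z$ be the sum of the $\Gamma z_k$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{approx}]
Lemma~\ref{rows} acts componentwise, so it applies to scalar fields of
weight $w_i$. If $u$ is any piecewise polynomial, then
$\iota u-\Gamma\delta\iota u\equiv\iota Ju$ for a superspline $Ju$. The
map $J$ is admissible. If $u$ coincides on $\omega_K$ with a single
polynomial which the transfers reproduce, then $\delta\iota u$ vanishes
near $K$, and $Ju=u$ on $K$.

Suppose first that $p<p_0+w_i+t$, so that $p$ is bounded. Construct $J$
from transfers which reproduce the degree $\max(r_0,t)$, and apply it to
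the elementwise $L^2$ projection of $u$ onto the polynomials of degree
$t-1$. The Bramble--Hilbert lemma gives the estimate.

Otherwise $N=p-w_i-p_0$ satisfies $N\ge t$ and $N+1\ge p/C$. For the
weight zero, the functions $\zeta_K=J1_K$ have degree at most $p_0$,
are supported in $\bar\omega_K$, and sum to one. They satisfy
$|\nabla^k\zeta_K|\le Ch_K^{-k}$. We use the Bramble--Hilbert lemma, local
extension, and simultaneous polynomial approximation on a cube, as in
\cite{Melenk}. These give polynomials $u_K$ of degree at most $N$ whose
error in the $H^k$ seminorm on the support of $\zeta_K$ is at most
$C(h_K/p)^{t-k}|u|_{t,\omega_K}$, for $0\le k\le t$. Take
$u_h=\sum_K\zeta_Ku_K\in X_p^i$.
\end{proof}

\section{The construction of the homotopy}\label{construction}

By Lemma~\ref{descent}, to find a potential of $f\in X^i$ it is enough to
solve $\partial z\equiv\iota f$ with bounds. We shall do this in a larger
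double complex, in which the polynomial attached to a face is accompanied
by a form on a cone over the face.

\subsection{Forms on cones}
Let $\dim F<n$. We define
\[
S_F=\Bigl\{\,\lambda=(\lambda_v)_{v\in F}\Bigm|\lambda_v\ge0,\
\rho:=1-\sum_{v\in F}\lambda_v\ge0\,\Bigr\}.
\]
This is a cone with apex $0$, and its base $\{\rho=0\}$ is identified
with $F$. For $G\subset F$ we have $S_G\subset S_F$. Through the map
$x\mapsto\lambda_F(x)$, a function on $S_F$ is also a function on any
element containing $F$. Up to constants, its seminorms in $\cW_F^s$ do
not depend on that element.

Let $o$ be the barycenter of $F$, and
$\bar x(\lambda)=\sum\lambda_vv+\rho o$. If $\psi$ is a polynomial
$i$-form on $S_F$ with values in $\TT$, then by its \emph{components} we
mean the coefficients of $e^{\bar x\cdot B}\psi$. Those in $\TT_g$ have
weight $i+g$. The level and the seminorms of $\psi$ refer to these
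components. Replacing $o$ by a nearby point $o'$ multiplies them by
$e^{\rho(o'-o)\cdot B}$. This is admissible by \eqref{rules}, because each
factor $B$ lowers the weight by one and comes with a factor $\rho$.

We now define complexes $(E^i(F),d)$. If $F$ is an element, then
$E^i(F)=\P(V^i)$, with $d=D$ and the norm of $W^{\sigma-w_i,q}(F)$.
Otherwise $E^i(F)$ consists of the pairs $(\eta,\psi)$ of polynomial
$\TT$-valued $i$-forms, on $\R^n$ and on $S_F$ respectively, such that
\[
e^{-x\cdot B}\eta\ \text{ and }\ \psi\
\text{ have the same pullback to }F.
\]
We put $d(\eta,\psi)=(\dd_B\eta,\dd\psi)$, and we measure the components
of weight $w$ in $\cW_F^{\sigma-w}(K_F)$. The index $\sigma-w$ may be
negative. We write $(\eta,\psi)\equiv0$ if $\eta$ is flat on $F$ and
$\psi=0$. By \eqref{rcond}, a flat $\eta$ has zero pullback to $F$. The
space $E^0(F)$ contains a copy of $\TT$, formed by the pairs
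$(e^{x\cdot B}\tau,\tau)$.

\begin{lemma}\label{columns}
For each face $F$ there are admissible maps
$\kappa:E^i(F)\to E^{i-1}(F)$ and $P:E^i(F)\to E^i(F)$, which respect
$\equiv$, such that $d\kappa+\kappa d\equiv I-P$. For $i=0$, $P$ is a
projection onto $\TT$, and for $i\ge1$ it is zero.
\end{lemma}

\begin{proof}
For an element this is Lemma~\ref{poincare}. Let $l=n-\dim F\ge1$.

\emph{The cone.} Let $R_F$ be the classical Poincar\'e operator on $S_F$
centered at the apex,
\[
R_F\psi(\lambda)=\int_0^1t^{i-1}\,\lambda\,\lrcorner\,\psi(t\lambda)\,dt.
\]
Then $\dd R_F\psi+R_F\dd\psi=\psi-\psi_0$, where $\psi_0=\psi(0)$ if
$i=0$, and $\psi_0=0$ otherwise. We have
$\bar x(\lambda)-\bar x(t\lambda)=(1-t)(\bar x(\lambda)-o)$. So a
component of $R_F\psi$ of weight $w$ is a sum of terms
\[
(\text{polynomial of degree }j+1)\cdot
\int_0^1t^{i-1}(1-t)^jf(t\lambda)\,dt,
\]
where $f$ is a component of $\psi$ of weight $w+j+1$. Thus the level is
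preserved. We must show that the integral maps $\cW_F^s$ into
$\cW_F^{s+j+1}$.

Differentiate it $k$ times, and put $\rho'=\rho(t\lambda)$. The range
$\rho'\ge1/2$ is controlled by the Sobolev inequality. Since
$\rho'\ge\max(\rho,1-t)$, we have
\[
\rho^{(k-s-j-1)_+}(1-t)^j|\nabla^kf(t\lambda)|
\le\frac{\phi(t\lambda)}{\rho'},\qquad
\phi=\rho^{(k-s)_+}|\nabla^kf|.
\]
The measure which $K_F$ induces on $S_F$ is a multiple of
$\rho^{l-1}d\lambda$. On each ray from the apex, the range $\rho'<1/2$ is
therefore controlled by Hardy's inequality
\[
\int_0^{1/2}\Bigl(\int_\rho^{1/2}\phi(\rho')\frac{d\rho'}{\rho'}\Bigr)^q
\rho^{l-1}d\rho\le\Bigl(\frac ql\Bigr)^q
\int_0^{1/2}\phi(\rho)^q\rho^{l-1}d\rho.
\]
Hence $R_F$ is admissible.

The map $L\psi=e^{x\cdot B}\lambda_F^*\psi$, from forms on $S_F$ to forms
on $K_F$, satisfies $\dd_BL=L\dd$. It is admissible by \eqref{rules},
because $x-\bar x(\lambda_F(x))$ vanishes on $F$.

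\emph{The normal directions.} Take Euclidean coordinates $(x',\mu)$ with
$F\subset\{\mu=0\}$, and let $\Phi_t(x',\mu)=(x',t\mu)$. Conjugating
Cartan's formula by $e^{x\cdot B}$ gives $\dd_BN_1+N_1\dd_B=I-N_0$, where
\[
N_0\eta=e^{\mu\cdot B}\Phi_0^*\eta,\qquad
N_1\eta=\int_0^1e^{(1-t)\mu\cdot B}\,
\Phi_t^*(\mu\,\lrcorner\,\eta)\frac{dt}t.
\]
The form $N_1\eta$ vanishes on $F$. The form $N_0\eta$ is determined by
the pullback of $\eta$ to $F$, and has the same pullback.

A block of $N_0$ or $N_1$ from weight $w$ to weight $w'$ acts only on the
variables $\mu$, and it raises the degree of a homogeneous polynomial in
$\mu$ by exactly $w-w'$. Any such linear map can be written as
$\sum_\gamma c_\gamma(\mu)\partial_\mu^\gamma$, with $c_\gamma$
homogeneous of degree $|\gamma|+w-w'$; the $c_\gamma$ are found
recursively by testing on monomials. Each term preserves flatness, and is
admissible by \eqref{rules}. The terms with $|\gamma|\ge r_0$ have flat
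values. We omit them. This makes $N_0$ and $N_1$ admissible, and keeps the
identities above modulo flat forms.

Finally, define
\[
\kappa(\eta,\psi)=(N_1\eta+N_0LR_F\psi,\ R_F\psi),\qquad
P(\eta,\psi)=(e^{x\cdot B}\psi_0,\ \psi_0).
\]
The first pair satisfies the pullback condition. The pullback condition
for $(\eta,\psi)$ gives $N_0\eta\equiv N_0L\psi$. So the first entry of
$(d\kappa+\kappa d)(\eta,\psi)$ is, modulo flat forms,
\[
\eta-N_0\eta+N_0L(\psi-\psi_0)\equiv\eta-e^{x\cdot B}\psi_0.
\]
The second entry is $\psi-\psi_0$.
\end{proof}

\subsection{Averages over the barycentric subdivision}
A $k$-flag $\varphi$ determines the oriented $k$-simplex $[\varphi]$
spanned by the barycenters of $F_0,\dots,F_k$. We push these simplices
into $\Omega$ and spread them out, as in \cite{CW,EG}. Since $\Omega$ is
Lipschitz, there are a smooth vector field $\xi$ and $c_0>0$ such that
$y+t(\xi(y)+c_0z)\in\Omega$ for $y\in\bar\Omega$, $0<t\le c_0$, and
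$|z|\le1$; see \cite{EG}. Let $h_v$ be the largest diameter of an element
containing $v$, and set
\[
Y(y,z)=y+\varepsilon\Bigl(\sum_vh_v\lambda_v(y)\Bigr)(\xi(y)+c_0z).
\]
If $v\in F_k$, then $\lambda_v\ge1/(n+1)$ on $[\varphi]$, and $\lambda_v$
has Lipschitz constant at most $C/h_v$ on $\bar\Omega$. So we can fix
$\varepsilon>0$, depending only on $\Omega$ and the shape constant, such
that
\begin{equation}\label{instar}
Y(y,z)\text{ lies in an element containing }F_k,
\qquad y\in[\varphi],\ |z|\le1.
\end{equation}

Fix a smooth $\theta$ with compact support in the open unit ball and with
integral one. For a face $G\subset F_k$ with $\dim G<n$, define
\[
\Psi_z:[\varphi]\times S_G\to\bar\Omega,\qquad
\Psi_z(y,\lambda)=\sum_{v\in G}\lambda_vv+\rho\,Y(y,z).
\]
For $u\in X^i$ put
\[
A_\varphi^Gu=\int\theta(z)\int_{[\varphi]}
\Psi_z^*\bigl(e^{-x\cdot B}\alpha u\bigr)\,dz.
\]
The inner integral is integration along the first factor, so the result
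is an $(i-k)$-form on $S_G$. The order of $\alpha$ is at most
$r_{n-1}-w_i$, so $\alpha u$ is a piecewise polynomial. It is continuous
if $i<n$.

\begin{lemma}\label{chains}
The form $A_\varphi^Gu$ is polynomial, and $A_\varphi^G$ is admissible
when $u$ is measured in $W^{\sigma-w_i,q}$ of the union of the elements
containing $F_k$. The pullback of $A_\varphi^Gu$ to $S_{G'}$,
$G'\subset G$, is $A_\varphi^{G'}u$. Its pullback to $G$ is that of
$e^{-x\cdot B}\alpha u$ if $k=0$, and is zero if $k\ge1$. Moreover,
\begin{equation}\label{stokes}
A_\varphi^GDu=(-1)^k\,\dd A_\varphi^Gu
+\sum_{j=0}^k(-1)^jA_{\varphi\setminus F_j}^Gu,
\end{equation}
where the sum is absent if $k=0$.
\end{lemma}

\begin{proof}
We have $\dd\Psi_z=\sum_v(v-Y)\dd\lambda_v+\rho\,\dd_yY$ and
$\bar x-\Psi_z=\rho(o-Y)$. So a component of $A_\varphi^Gu$ in $\TT_g$,
which has weight $w=i-k+g$, is a sum of terms
\begin{equation}\label{terms}
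\rho^{k+j}\int_{[\varphi]}\int\theta(z)\,c(y,z)\,
(\partial^\gamma u)(\Psi_z(y,\lambda))\,dz\,dy,
\qquad|\gamma|=w+k+j-w_i.
\end{equation}
Here $j\ge0$, and $c$ is a polynomial in $z$ with bounded coefficients.

For almost all $(y,z)$, the point $Y$ is interior to an element, which
contains $G$ by \eqref{instar}. Then $\Psi_z(y,\cdot)$ maps $S_G$
affinely into that one element. Hence \eqref{terms} is a polynomial, of
degree at most $p-w$ if $u\in X_p^i$. For each $y$, Lemma~\ref{average}
bounds the inner integral in $\cW_G^{\sigma-w_i-|\gamma|}$. By
\eqref{rules}, the factor $\rho^{k+j}$ raises the index to $\sigma-w$.

The statements on pullbacks follow from the definition and from the factor
$\rho^k$. For smooth $u$, \eqref{stokes} is Stokes' theorem on
$[\varphi]$, since
$\dd(e^{-x\cdot B}\alpha u)=e^{-x\cdot B}\alpha Du$. For $\rho>0$, all
its terms pair $u$ with test functions in $\Omega$. So it extends to
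$u\in X^i$ by mollification.
\end{proof}

\subsection{The enlarged double complex}
For $G\subsetneq F$ we define restriction maps $E^i(F)\to E^i(G)$, using
the transfer $T$ from $K_F$ to $K_G$ along $G$:
\begin{align*}
u&\mapsto(\alpha Tu,\ A_{(F)}^Gu)&&\text{if $F$ is an element},\\
(\eta,\psi)&\mapsto(T\eta,\ \psi|_{S_G})&&\text{otherwise}.
\end{align*}
They are admissible by Lemmas~\ref{restrict}, \ref{transfer}, and
\ref{chains}. They respect $\equiv$. Modulo $\equiv$ they commute with
$d$, and the composition of two restrictions is the restriction.

Let $\hat\cC^{k,i}$ be the space of families $(c_\varphi)$, indexed by
$k$-flags, with $c_\varphi\in E^i(F_k)$. Define $\delta$ by
\eqref{delta}, with restriction in place of $T$, and define $\hat\cC^j$
and $\partial=\delta+(-1)^kd$ as before. We connect this complex to the
earlier ones by two maps.

The map $\cA:X^i\to\hat\cC^i$ is given by
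\[
(\cA u)_\varphi=\begin{cases}
u|_K&\text{if }\varphi=(K),\ K\in\T_h,\\
\bigl(\alpha T(u|_{K_F}),\ A_{(F)}^Fu\bigr)
&\text{if }\varphi=(F),\ \dim F<n,\\
\bigl(0,\ A_\varphi^{F_k}u\bigr)
&\text{if $\varphi$ is a $k$-flag, }k\ge1.
\end{cases}
\]
Here $T$ is the transfer from $K_F$ to itself along $F$. By
Lemmas~\ref{transfer} and \ref{chains}, $\cA$ is admissible. It satisfies
$\partial\cA\equiv\cA D$. Indeed, for the second entries this is
\eqref{stokes}. For the first entries it holds because the polynomial
pieces of $u$ around a face agree modulo fields flat on that face.

The map $\hat\beta:\hat\cC^{k,i}\to\cC^{k,i}$ is the identity on the
flags $(K)$, and sends $(\eta,\psi)$ to $\beta\eta$ on all other flags.
It is admissible if $w_i\le\sigma$. Since $\beta\alpha=I$, we have
$\partial\hat\beta\equiv\hat\beta\partial$ and $\hat\beta\cA\equiv\iota$.

\begin{lemma}\label{GK}
There are maps $\cG:X^i\to\cC^{i-1}$ and $\cK:X^i\to\cC^i$ with
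\[
\iota\equiv\partial\cG+\cG D+\cK,\qquad\partial\cK\equiv\cK D.
\]
The map $\cK$ is admissible, and its values have level $p_0$. The map
$\cG$ is admissible if $w_{i-1}\le\sigma$, and is zero if $i=0$.
\end{lemma}

\begin{proof}
Apply $\kappa$ and $P$ flag by flag, and let $\kappa'=(-1)^k\kappa$ on
$\hat\cC^{k,i}$. Put $Z=-(\delta\kappa'+\kappa'\delta)$. By
Lemma~\ref{columns},
\[
N:=P+Z\equiv I-\partial\kappa'-\kappa'\partial.
\]
So $N$ commutes with $\partial$ modulo $\equiv$, and
$\kappa'(I+N+\dots+N^n)$ is a homotopy between $I$ and $N^{n+1}$.

The map $Z$ raises $k$, so $Z^{n+1}=0$. The range of $P$ lies in the
spaces $\hat\cC^{k,0}$, on which $\kappa'$ and $Z$ vanish. With
$Z_*=I+Z+\dots+Z^n$, the homotopy is therefore $\kappa'Z_*$, and
$N^{n+1}=PZ_*$. We take $\cG=\hat\beta\kappa'Z_*\cA$ and
$\cK=\hat\beta PZ_*\cA$. All entries of $\cK u$ lie in $\TT$, so they
have level $p_0$.
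\end{proof}

\subsection{Proof of Theorem~\ref{main}}
On fields of level $p_0$ all our norms are equivalent. So $\cE$ and $\cF$
are bounded on such data without any restriction on $\sigma$.

\emph{Closed fields.} Let $f\in X^i$ with $Df=0$. Then
$\partial\cK f\equiv0$, and Lemma~\ref{descent} gives
$\cK f\equiv\iota\cE\cK f+\partial\cF\cK f$. By Lemma~\ref{GK},
\[
\partial(\cG f+\cF\cK f)\equiv\iota(f-\cE\cK f).
\]
Hence $H_0f=\cE(\cG f+\cF\cK f)\in X^{i-1}$ satisfies
\begin{equation}\label{H0}
DH_0f=f-\cE\cK f,\qquad\cE\cK f\in X_{p_0}^i.
\end{equation}
For $i=0$ we take $H_0=0$. The map $H_0$ is admissible whenever
$w_{i-1}\le\sigma\le r_{n-1}$. Note that this range allows $f$ to be
measured in $W^{-m_{i-1},q}$.

\emph{General finite element fields.} Let $u\in X^i$. Then
$\partial(\cK u-\cF\cK Du)\equiv\iota\cE\cK Du$. So
\[
Uu=\cE(\cK u-\cF\cK Du)\in X_{p_0}^i
\]
satisfies $DUu=\cE\cK Du$. By \eqref{H0}, the field
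$\tilde u=u-H_0Du-Uu$ is closed. We define
\[
Hu=H_0\tilde u,\qquad W=I-DH-HD.
\]
Then $W$ commutes with $D$. From $HDu=H_0Du-H_0UDu$ and \eqref{H0} we get
\[
Wu=Uu+\cE\cK\tilde u+H_0UDu\in X_{p_0}^i.
\]
Take $\sigma=w_i+s$. The maps $H_0D$, $U$, and $UD$ are then admissible,
and hence so are $H$ and $W$. This proves all statements of the theorem
for $u\in X^i$ and irrational $q$.

\emph{Extension and interpolation.} The space $X^i$ contains all
polynomials, so it is dense in $W^{s,q}(\Omega;V^i)$. For irrational $q$,
the operators $H$ and $W$ therefore extend by continuity, with the bounds
in (3). The extensions for different $s$ and $q$ agree, because $\Omega$
is bounded. The range of $W$ stays in the finite dimensional space
$X_{p_0}^i$.

Now let $q\in(1,\infty)$ be arbitrary, and choose irrational exponents
with $1<q_0<q<q_1$. Fix $K$, and dilate so that $h_K=1$. For
$|\gamma|\le s+m$, the map
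\[
g\mapsto\partial^\gamma H\bigl(((1-\Delta)^{-s/2}g)|_\Omega\bigr)\big|_K
\]
is bounded from $L^{q_j}(\R^n)$ to $L^{q_j}(K)$ for $j=0,1$. By the
Riesz--Thorin theorem it is bounded for the exponent $q$. Since $Hu|_K$
depends only on $u|_{\omega_K}$, local extension gives the bound for $H$
in (3). We already know that $Hu\in W^{s+m,q_0}(\Omega)$, so
$Hu\in W^{s+m,q}(\Omega)$. The same argument applies to $W$.

Finally, the identities in (2) hold for polynomials. By (3) with $q=2$
and Lemma~\ref{poincare}(2), they hold on $H(D^i)$. \qed

\section{A discrete elasticity complex}\label{elasticity}

For the complex \eqref{elas} the weights are $0,1,3,4$, and $\bar g=1$.
The smallest choice in \eqref{rcond} is $(r_0,r_1,r_2)=(13,7,4)$. For
$p\ge25$ the complex \eqref{fecomplex} becomes
\begin{equation}\label{discrete-elas}
\TT\hookrightarrow W_h\xrightarrow{\ \epsilon\ }\Theta_h
\xrightarrow{\curl\curl^*}\Sigma_h\xrightarrow{\div}V_h\to0.
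\end{equation}
The shape functions are all polynomials of degree $p$, $p-1$, $p-3$, and
$p-4$, respectively. This is a subcomplex of $H^4\to H^3\to H^1\to L^2$.
In particular, the stresses are continuous. The displacements in $V_h$
may jump across triangular faces, but are constrained on edges and at
vertices.

By Theorem~\ref{projections}, \eqref{discrete-elas} has the same
cohomology as the continuous complex, so it is exact if $\Omega$ is
contractible. Corollary~\ref{potential} gives right inverses of all three
operators, on their ranges, with bounds independent of $h$ and $p$. For
example, on a contractible domain every divergence-free $S\in\Sigma_h$
has the form $S=\curl\curl^*E$, with $E\in\Theta_h$ and
$\|E\|_2\le C\|S\|_0$. The stability constants of the discrete Hodge
Laplace problems depend only on the continuous complex and on the norms of
the commuting projections \cite[Section~3]{AFW}. So they too are uniform
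in $h$ and $p$, at every place in the complex.

We conclude with the Hellinger--Reissner method for a clamped body. Let
the compliance tensor $A$ be symmetric, bounded, and uniformly positive
definite, and let $f\in L^2(\Omega;\R^3)$. The stress
$S\in H(\div,\Omega;\Sym)$ and the displacement $u\in L^2(\Omega;\R^3)$
satisfy
\begin{equation}\label{HR}
(AS,E)+(\div E,u)=0,\qquad(\div S,v)=(f,v)
\end{equation}
for all $E$ and $v$ in these spaces.

\begin{theorem}
The Galerkin discretization of \eqref{HR} has a unique solution
$(S_h,u_h)\in\Sigma_h\times V_h$. With $C$ independent of $h$ and $p$,
\begin{gather*}
\|S-S_h\|_0\le C\Bigl(e_p(S)+\frac hp\,e_p(f)\Bigr),\\
\|\div(S-S_h)\|_0=e_p(f),\\
\|u-u_h\|_0\le e_p(u)+C\|S-S_h\|_0.
\end{gather*}
In particular, $\|S-S_h\|_0\le C_t(h/p)^t\|S\|_t$ for integers
$1\le t\le p-2$.
\end{theorem}

\begin{proof}
By Korn's inequality and the Riesz representation theorem, every
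$g\in H^{-1}(\Omega;\R^3)$ is the divergence of a symmetric field whose
$L^2$ norm is at most $C\|g\|_{-1}$. So Corollary~\ref{potential} gives a
uniformly bounded right inverse of $\div:\Sigma_h\to V_h$. Hence the
discrete solution exists and is unique, and $\div S_h$ is the $L^2$
projection $f_h$ of $f$.

Since $f-f_h$ is orthogonal to $V_h$, Lemma~\ref{approx} with $t=1$ gives
$\|f-f_h\|_{-1}\le C(h/p)e_p(f)$. Choose a symmetric $S'$ with
$\div S'=f-f_h$ and $\|S'\|_0\le C(h/p)e_p(f)$. The field
$E=\Pi_p(S-S')$ has divergence $f_h$. Since $e_p(f_h)=0$, \eqref{est1}
gives
\[
\|S-E\|_0\le C(e_p(S)+\|S'\|_0).
\]
Because $E-S_h$ is divergence-free, $(A(S-S_h),E-S_h)=0$. This proves the
first estimate.

For the third, let $\bar u$ be the $L^2$ projection of $u$ onto $V_h$.
Take $E\in\Sigma_h$ with $\div E=\bar u-u_h$ and
$\|E\|_0\le C\|\bar u-u_h\|_0$. Then
$\|\bar u-u_h\|_0^2=-(A(S-S_h),E)$, which gives the bound. The last
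statement follows from Lemma~\ref{approx}.
\end{proof}

\end{document}
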